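\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{questions}[theorem]{Questions}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\dom}{dom}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title[The Lipschitz structure of injective spaces]{Linked families and the Lipschitz structure of $\ell_\infty$ and other injective Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in {\sf ZFC} that $\ell_\infty$ is not determined by its Lipschitz structure and that injectivity is not preserved by Lipschitz isomorphisms. More precisely:
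\begin{enumerate}
\item $\ell_\infty$ is Lipschitz isomorphic to $L_\infty(\{0,1\}^{\cc})$, to one of its own uncomplemented ideals, and to $2^\cc$ pairwise nonisomorphic $1$-injective spaces;
\item an infinite dimensional injective space is Lipschitz isomorphic to $\ell_\infty$ if and only if it embeds uniformly into $\ell_\infty$.
\end{enumerate}
It follows that neither $\ell_\infty/c_0$ nor any infinite dimensional injective space is determined by its Lipschitz structure.

We also classify the spaces $L_\infty(\mu)$, for all localizable measures $\mu$, up to Lipschitz isomorphism and up to uniform homeomorphism. For $\sigma$-finite measures the only invariant is the density of the space.

The isomorphisms come from maps between complete Boolean algebras which are only required to preserve disjointness.
\end{abstract}

\maketitle

\section{Introduction}

Notation and the standard facts that we use are collected in Section~2. A Banach space is {\sl injective} if it is complemented in each of its superspaces, and {\sl $1$-injective} if the projections can be chosen of norm one. The $1$-injective spaces are exactly the spaces $C(K_\B)$, where $K_\B$ is the Stone space of a complete Boolean algebra $\B$. A {\sl Lipschitz isomorphism} is a Lipschitz bijection with Lipschitz inverse. A Banach space $X$ is {\sl determined by its Lipschitz structure} if every Banach space Lipschitz isomorphic to $X$ is linearly isomorphic to $X$.

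How much of $\B$ can be recovered from $C(K_\B)$ depends on the maps that one allows. Isometries preserve everything, while linear isomorphisms lose some information. For instance, Koszmider and Rojek \cite{KR} proved that under $\mathsf{MA}_{\sigma\text{-linked}}(\omega_1)$ any two almost disjoint families of size $\omega_1$ are matched by a linear automorphism of $\ell_\infty/c_0$, which is false for Boolean automorphisms. Still, linear isomorphisms preserve a good deal. By a theorem of Rosenthal \cite{Ros2}, for finite measures $\mu,\nu$ the spaces $L_\infty(\mu)$ and $L_\infty(\nu)$ are isomorphic exactly when $L_1(\mu)$ and $L_1(\nu)$ have the same density. Here we ask what remains of the theory of injective spaces under Lipschitz isomorphisms.

The spaces $\ell_p$ and $L_p$ for $1<p<\infty$ \cite{HM} and the space $c_0$ \cite{GKL} are determined by their Lipschitz structure. Aharoni and Lindenstrauss \cite{AL} showed that $c_0(\cc)$ is not. They did so by lifting to $\ell_\infty$, in a Lipschitz way, a copy of $c_0(\cc)$ in $\ell_\infty/c_0$ given by an almost disjoint family. Separable examples were announced only recently \cite{OAI,Tan}. For $\ell_\infty$ the problem is recorded as open, both for Lipschitz isomorphisms and for uniform homeomorphisms, in Table~1 of \cite{GLZ}. The natural candidate $c_0\oplus\ell_\infty/c_0$ was ruled out by Kalton \cite{Kal}, who proved that $\ell_\infty/c_0$ does not even embed uniformly into $\ell_\infty$.

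Our first result solves this problem. We write $\mu_\lambda$ for the usual product measure on $\{0,1\}^\lambda$.

\begin{theorem}\label{main}
The following spaces are Lipschitz isomorphic to $\ell_\infty$:
\begin{enumerate}
\item $L_\infty(\mu_\lambda)$ for $\omega\leq\lambda\leq\cc$;
\item $C(K_\B)$ for every infinite, complete, $\sigma$-linked Boolean algebra $\B$;
\item every infinite dimensional injective space which embeds uniformly into $\ell_\infty$.
\end{enumerate}
For uncountable $\lambda$ the space in {\rm(1)} admits no one-to-one operator into $\ell_\infty$. The spaces in {\rm(2)} fall into $2^\cc$ linear isomorphism classes.
\end{theorem}

\begin{proof}
Item (2) is a case of Proposition \ref{equivalent}. It implies (1) by Proposition \ref{measure-free}. Item (3) is Proposition \ref{embeds}. For the last two assertions use Propositions \ref{no-injection} and \ref{many}.
\end{proof}

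The number $2^\cc$ is the largest possible, as there are only $2^\cc$ Banach spaces of cardinality $\cc$. All the spaces above are injective, but this is not forced.

\begin{theorem}\label{main-ideal}
There is a closed ideal $J$ of the algebra $\ell_\infty$ such that
\begin{enumerate}
\item $J$ is not complemented in $\ell_\infty$, and so is not injective;
\item $J$ and $\ell_\infty/J$ are Lipschitz isomorphic to $\ell_\infty$;
\item some Lipschitz automorphism of $\ell_\infty$ maps $J$ onto the ideal of all sequences supported by the even numbers.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $W=L_\infty(\mu_{\omega_1})$. By Propositions \ref{measure-free} and \ref{lifting} there is an algebra homomorphism $Q:\ell_\infty\to W$ with a Lipschitz right inverse. Identify $\ell_\infty$ with $\ell_\infty\oplus\ell_\infty$ and let $J=\ker Q\oplus\ell_\infty$. This is the kernel of $(x,x')\mapsto Qx$, which also has a Lipschitz right inverse.

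A complement of $J$ would be a copy of $W$ in $\ell_\infty$, so Theorem \ref{main} gives (1). Lemmas \ref{AL} and \ref{decomposition}(1) show that $J$ is Lipschitz isomorphic to $\ell_\infty$, and so is $W$ by Theorem \ref{main}. This gives (2). The Lipschitz isomorphism from $\ell_\infty$ onto $W\oplus J$ given by Lemma \ref{AL} maps $J$ onto $\{0\}\oplus J$. To get (3), apply on each summand a Lipschitz isomorphism onto $\ell_\infty$ which sends $0$ to $0$.
\end{proof}

Since $J^{**}$ is injective, $J$ is not complemented in its bidual. So being injective, being isomorphic to a dual space and being complemented in the bidual all fail to be Lipschitz invariants within the class of $\ell_\infty$ alone. The failure of uniqueness passes to many other spaces.

\begin{theorem}\label{main-others}
Suppose that $X$ contains a copy of $\ell_\infty$ and that either
\begin{enumerate}
\item $X$ is isomorphic to a complemented subspace of $C(K)$ for a compact $F$-space $K$, or
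\item $X$ admits a one-to-one operator into $\ell_\infty$.
\end{enumerate}
Then $X$ is not determined by its Lipschitz structure. This applies to every infinite dimensional injective space, to $\ell_\infty/c_0$ and to the space of all operators on $\ell_2$.
\end{theorem}

\begin{proof}
The space $X$ is isomorphic to $X_0\oplus\ell_\infty$ for some $X_0$. So it is Lipschitz isomorphic to $X_0\oplus J$ and to $X_0\oplus L_\infty(\mu_{\omega_1})$. In case (1) it is not isomorphic to the former by Proposition \ref{F-space}. In case (2) it is not isomorphic to the latter by Proposition \ref{no-injection}. Case (1) covers infinite dimensional injective spaces by (F2) and (F5) of Section~2.
\end{proof}

Item (1) of Theorem \ref{main} has a counterpart at every density, which should be compared with Rosenthal's linear classification.

\begin{theorem}\label{main-density}
Let $\B$ be an infinite complete Boolean algebra such that $K_\B$ carries a strictly positive Radon probability measure, and let $\lambda$ be the density of $C(K_\B)$. Then $C(K_\B)$ is Lipschitz isomorphic to $L_\infty(\mu_\lambda)$.

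In particular, infinite dimensional spaces $L_\infty(\mu)$ and $L_\infty(\nu)$ with $\mu,\nu$ $\sigma$-finite are Lipschitz isomorphic if and only if they have the same density.
\end{theorem}

\begin{proof}
Combine Propositions \ref{positive} and \ref{equivalent}.
\end{proof}

Without $\sigma$-finiteness further invariants appear. Let $\theta$ be $0$ or an infinite cardinal. Call $b\in\B$ {\sl $\theta$-small} if every disjoint family of nonzero elements below $b$ has size at most $\theta$, and put
$$d_\theta(\B)=\min\big\{|\{a\in\B: a\wedge b=0\}| : b\in\B \text{ is $\theta$-small}\big\}.$$
Thus $d_0(\B)=|\B|$, and for a c.c.c. algebra all the other values equal $1$.

\begin{theorem}\label{main-class}
Let $\mu,\nu$ be localizable measures with infinite measure algebras $\A,\B$. The following are equivalent:
\begin{enumerate}
\item $L_\infty(\mu)$ and $L_\infty(\nu)$ are Lipschitz isomorphic;
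\item each of these spaces embeds uniformly into the other;
\item $d_\theta(\A)=d_\theta(\B)$ for $\theta=0$ and for all infinite $\theta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by Proposition \ref{order}. If (3) holds, then $\A\approx\B$ in the sense of Definition \ref{def-order}, again by Proposition \ref{order}. Let $\B'$ be the algebra given by Lemma \ref{normal} for $\B$. It is isomorphic to its countable power. So both spaces are Lipschitz isomorphic to $C(K_{\B'})$ by Proposition \ref{equivalent}.
\end{proof}

Several ingredients are known. Lipschitz right inverses of operators were used to build Lipschitz isomorphisms in \cite{AL}. Linear left inverses of nonlinear embeddings go back to Figiel \cite{Fig} and to Godefroy and Kalton \cite{GK}. From \cite{Kal} we take the treatment of embeddings into $\ell_\infty$ and the use of interlacing sets of ordinals. The $\sigma$-linkedness of the measure algebra of $\mu_\cc$ is due to Dow and Steprans \cite{DS}. The point of our argument is that linked families, although they define no linear functionals, do define nonexpansive ones. Completeness of the algebra then turns the resulting embedding into a right inverse of an operator.

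Section 3 contains these lifting results, and Section 4 applies them to measure algebras. Section 5 separates the spaces linearly. Section 6 proves the results needed for Theorem \ref{main-class}, and Section 7 lists what we could not decide.

\section{Preliminaries}

\subsection{Notation and standard facts}

Banach spaces are real, operators are linear and bounded, and direct sums carry the supremum norm. We write $X\sim Y$ if $X$ and $Y$ are Lipschitz isomorphic. A {\sl uniform embedding} is a one-to-one map which is uniformly continuous together with its inverse. The space of bounded functions from $\kappa$ to $X$ is $\ell_\infty(\kappa,X)$. An integer $n$ is identified with $\{0,\dots,n-1\}$, the symbol $f|A$ denotes restriction, and $\cc=2^\omega$.

Elements of a Boolean algebra $\B$ are treated as clopen subsets of $K_\B$, and $\B^+=\B\setminus\{0\}$. For infinite $\B$ the density of $C(K_\B)$ is $|\B|$. Direct products of algebras correspond to $\ell_\infty$-sums of these spaces. A subset of $\B^+$ is {\sl linked} if no two of its elements are disjoint. The algebra is {\sl $\sigma$-linked} if $\B^+$ is a countable union of linked sets.

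For infinite $\lambda$ let $\M_\lambda$ be the measure algebra of $\mu_\lambda$, and let $\F_\lambda\subseteq\M_\lambda$ be the algebra of clopen subsets of $\{0,1\}^\lambda$. The algebra $\M_\lambda$ is c.c.c. and isomorphic to its countable power, and $|\M_\lambda|=|L_\infty(\mu_\lambda)|=\lambda^\omega$. We put $r_\alpha(x)=(-1)^{x(\alpha)}$ for $\alpha<\lambda$. The cylinder determined by a finite partial function $\sigma$ is $[\sigma]$.

We use the following results.
\begin{enumerate}
\item[(F1)] If $\B$ is complete, then $C(K_\B)$ is $1$-injective and each of its nonempty bounded subsets has a supremum \cite{AK}. Every continuous map of a compact Hausdorff space onto $K_\B$ has a continuous right inverse \cite{Gle}.
\item[(F2)] Every infinite dimensional injective space contains a copy of $\ell_\infty$ \cite{Ros1}.
\item[(F3)] The measure algebra $\B$ of a localizable measure $\mu$ is complete, and $L_\infty(\mu)$ is isometric to $C(K_\B)$. By Maharam's theorem $\B$ is isomorphic to $\wp(\Gamma)\times\prod_{i\in I}\M_{\lambda_i}$ for some sets $\Gamma, I$ and infinite cardinals $\lambda_i$. If $\mu$ is a probability and $L_1(\mu)$ has density at most $\lambda$, with $\lambda$ infinite, then $\B$ embeds into $\M_\lambda$. See \cite{Fre}.
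\item[(F4)] Every infinite complete algebra $\B$ has a subalgebra isomorphic to $\F_{|\B|}$ \cite{BF}. For $\B=\wp(\N)$ this is the classical independent family of size $\cc$.
\item[(F5)] A compact space is an $F$-space if disjoint open $F_\sigma$ sets have disjoint closures. Examples are $\beta\Gamma$ and $\beta\N\setminus\N$. The support of a Radon measure on a compact $F$-space is the Stone space of a complete algebra \cite{See}.
\item[(F6)] If $\mu$ is a probability, $\phi\in L_\infty(\mu)^*$ and $\varepsilon>0$, then there are $g\in L_1(\mu)$ and a set $A$ with $\mu(A)<\varepsilon$ such that $\phi(f)=\int fg\,d\mu$ for every $f$ vanishing on $A$ \cite{YH}.
\end{enumerate}

\subsection{Lipschitz factors}

We call $Y$ a {\sl Lipschitz factor} of $X$ if $X\sim Y\oplus Z$ for some Banach space $Z$.

\begin{lemma}[\cite{AL}]\label{AL}
If an operator $Q:X\to Y$ has a Lipschitz right inverse $s$, then $x\mapsto(Qx,x-s(Qx))$ is a Lipschitz isomorphism of $X$ onto $Y\oplus\ker Q$.
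\end{lemma}

\begin{proof}
The inverse is $(y,z)\mapsto s(y)+z$.
\end{proof}

The next lemma is Pe\l czy\'nski's decomposition method.

\begin{lemma}\label{decomposition}
Suppose that $X\sim\ell_\infty(\omega,X)$ and that $Y$ is a Lipschitz factor of $X$.
\begin{enumerate}
\item $X\oplus Y\sim X$.
\item If $X$ is also a Lipschitz factor of $Y$, then $X\sim Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a Lipschitz isomorphism of $X$ onto $Y\oplus Z$ which sends $0$ to $0$. Applied coordinatewise, it gives $X\sim\ell_\infty(\omega,Y)\oplus\ell_\infty(\omega,Z)$. The latter space absorbs one more copy of $Y$, which proves (1). In particular $X\oplus X\sim X$. If $Y\sim X\oplus Z'$, then $Y\sim X\oplus X\oplus Z'\sim X\oplus Y\sim X$.
\end{proof}

\subsection{Around a lemma of Kalton}

Sets of ordinals $\{\alpha_1,\dots,\alpha_k\}$ and $\{\beta_1,\dots,\beta_k\}$ {\sl interlace} if $\alpha_1<\beta_1<\dots<\alpha_k<\beta_k$. For real-valued maps and $\tau=\omega_1$ the following lemma is from \cite{Kal}. It is needed only in Sections 6 and 7.

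\begin{lemma}\label{concentration}
Let $\tau$ be a regular uncountable cardinal, and let $\A$ be a complete Boolean algebra with no disjoint family of size $\tau$. Suppose that $f:[\tau]^k\to C(K_\A)$ satisfies $\|f(v)-f(w)\|\leq\delta$ whenever $v,w$ interlace. Then there is a club $C\subseteq\tau$ such that $\|f(v)-f(w)\|\leq\delta$ for all $v,w\in[C]^k$.
\end{lemma}

\begin{proof}
Call $A\subseteq[\tau]^j$ large if it meets $[C]^j$ for every club $C$. For $j\geq1$ let $\partial A$ consist of those $v\in[\tau]^{j-1}$ for which $v\cup\{\alpha\}\in A$ for unboundedly many $\alpha$.

If $A$ is large, so is $\partial A$. Indeed, suppose that $\partial A$ misses $[C]^{j-1}$. For $v\in[C]^{j-1}$ let $\beta(v)<\tau$ bound all $\alpha$ with $v\cup\{\alpha\}\in A$. Let $C'$ consist of those $\alpha\in C$ which exceed $\beta(v)$ for all $v\in[C\cap\alpha]^{j-1}$. Then $C'$ is a club and $A$ misses $[C']^j$.

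Consequently, if $A,B\subseteq[\tau]^k$ are large, then $\emptyset\in\partial^kA\cap\partial^kB$. We can therefore choose $\alpha_1<\beta_1<\alpha_2<\dots$ in turn, keeping $\{\alpha_1,\dots,\alpha_i\}\in\partial^{k-i}A$ and $\{\beta_1,\dots,\beta_i\}\in\partial^{k-i}B$. So some member of $A$ interlaces with some member of $B$.

Assume first that $f$ is real-valued. There is a club $C$ such that $[C]^k$ misses each of the sets $\{f<r\}$ and $\{f>r\}$, $r\in\Q$, which is not large. Suppose that $v,w\in[C]^k$ and $f(w)-f(v)>\delta$. Choose rationals $r>f(v)$ and $r'<f(w)$ with $r'-r>\delta$. Then $\{f<r\}$ and $\{f>r'\}$ are large, so they contain an interlacing pair. This contradicts the hypothesis.

In general, force with $\A^+$ and let $G$ be the generic filter. Each ground model $g\in C(K_\A)$ has a value $g(G)=\sup_{a\in G}\min_a g=\inf_{a\in G}\max_a g$. Moreover, $\|g-g'\|\leq\delta$ if and only if every condition forces $|g(G)-g'(G)|\leq\delta$. By the $\tau$-chain condition $\tau$ remains regular and uncountable. So the real-valued case, applied to $v\mapsto f(v)(G)$, provides a name $\dot C$ for a suitable club. By the chain condition again, the ordinals which every condition forces into $\dot C$ form a club $C$ (see \cite{Jech}). This $C$ is as required.
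\end{proof}

\section{On Lipschitz liftings of operators onto injective spaces}

\begin{definition}\label{def-order}
For Boolean algebras $\A,\B$ we write $\A\preceq\B$ if there is a map $h:\A^+\to\B^+$ such that $a\wedge a'=0$ implies $h(a)\wedge h(a')=0$. We write $\A\approx\B$ if $\A\preceq\B$ and $\B\preceq\A$.
\end{definition}

The relation $\preceq$ is transitive, and it holds when $\A$ is a subalgebra of $\B$. It suffices to define $h$ on a dense subset of $\A^+$, since we can first replace each $a$ by an element of that subset below $a$. Using the elements with only one nonzero coordinate, we see that
\begin{equation}\label{products}
\prod_{i\in I}\A_i\preceq\prod_{j\in I'}\B_j\quad\text{if $e:I\to I'$ is one-to-one and $\A_i\preceq\B_{e(i)}$ for all $i$.}
\end{equation}
Also, $\A\preceq\wp(\N)$ if and only if $\A$ is $\sigma$-linked, and $\wp(\N)\preceq\B$ for every infinite $\B$.

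For $\B=\wp(\N)$ the coordinates of the map $s$ below are essentially the functionals $f\mapsto\sup_{a\in\mathcal L}\min_a f$, with $\mathcal L$ linked. These are familiar from the theory of superextensions.

\begin{proposition}\label{lifting}
Let $\A\preceq\B$ be complete Boolean algebras. Then there are a unital algebra homomorphism $Q:C(K_\B)\to C(K_\A)$ and a $1$-Lipschitz map $s:C(K_\A)\to C(K_\B)$ such that $Q\circ s$ is the identity. In particular, $C(K_\A)$ is a Lipschitz factor of $C(K_\B)$.
\end{proposition}

\begin{proof}
Let $h$ witness $\A\preceq\B$. For $f\in C(K_\A)$ and $a\in\A^+$ let $f_a\in C(K_\B)$ be equal to $\min_a f$ on $h(a)$ and to $\min f$ elsewhere. Define
$$s(f)=\sup\{f_a:a\in\A^+\},$$
the supremum being taken in the lattice $C(K_\B)$. The map $s$ preserves the order, and $s(f+t)=s(f)+t$ for constants $t$. As $f\leq g+\|f-g\|$, it follows that $s$ is $1$-Lipschitz.

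We claim that
\begin{equation}\label{sandwich}
\min_a f\leq s(f)(q)\leq\max_a f\qquad\text{for all } a\in\A^+,\ q\in h(a).
\end{equation}
The first inequality holds because $s(f)\geq f_a$. For the second, let $g$ be equal to $\max_a f$ on $h(a)$ and to $\max f$ elsewhere. If $h(a')$ meets $h(a)$, then $a'$ meets $a$, and so $\min_{a'}f\leq\max_a f$. Hence $f_{a'}\leq g$ for every $a'\in\A^+$. Thus $s(f)\leq g$, and \eqref{sandwich} follows.

Consider the closed set
$$R=\{(p,q)\in K_\A\times K_\B: s(f)(q)=f(p)\text{ for all }f\in C(K_\A)\}.$$
Given $p\in K_\A$, pick $q_a\in h(a)$ for each clopen neighbourhood $a$ of $p$. By \eqref{sandwich} the net $s(f)(q_a)$ converges to $f(p)$ for every $f$. So $(p,q)\in R$ for any cluster point $q$ of the net $(q_a)$.

Therefore $R$ projects onto $K_\A$. By (F1) there is a continuous $\psi:K_\A\to K_\B$ whose graph lies in $R$. Put $Qg=g\circ\psi$. Then $Q(s(f))=f$ for all $f$, and Lemma \ref{AL} gives the last assertion.
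\end{proof}

\begin{proposition}\label{equivalent}
If $\A\approx\B$ are complete and $\B$ is isomorphic to its countable power, then $C(K_\A)\sim C(K_\B)$. In particular, $C(K_\A)\sim\ell_\infty$ if $\A$ is infinite, complete and $\sigma$-linked.
\end{proposition}

\begin{proof}
Apply Proposition \ref{lifting} in both directions and then Lemma \ref{decomposition}(2). For the second statement take $\B=\wp(\N)$.
\end{proof}

For a general injective space no Boolean algebra is available. The first two steps of the next proof reproduce observations from \cite{Kal}: uniform embeddability into $\ell_\infty$ implies Lipschitz embeddability, and the Lipschitz-free space over $\ell_\infty$ embeds linearly into $\ell_\infty$.

\begin{proposition}\label{embeds}
If an infinite dimensional injective space $Y$ embeds uniformly into $\ell_\infty$, then $Y\sim\ell_\infty$.
\end{proposition}

\begin{proof}
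Let $u$ be the embedding. Choose $\delta>0$ such that $\|u(y)-u(y')\|\geq2\delta$ whenever $\|y-y'\|\geq1$. Dividing segments into short pieces, we find $L$ such that $\|u(y)-u(y')\|\leq\delta+L\|y-y'\|$ for all $y,y'$. The functions
$$v_m(y)=\inf_{y'\in Y}\big(u(y')(m)+L\|y-y'\|\big)$$
are $L$-Lipschitz and satisfy $u(y)(m)-\delta\leq v_m(y)\leq u(y)(m)$. Hence $\sup_m|v_m(y)-v_m(y')|\geq\delta$ when $\|y-y'\|\geq1$. Let $j:Y\to\ell_\infty$ have the coordinates $(v_m(qy)-v_m(0))/(q\delta)$, for $m\in\N$ and rational $q>0$. Then $j$ is Lipschitz, and $\|j(y)-j(y')\|\geq1/q$ whenever $q\|y-y'\|\geq1$. So $\|j(y)-j(y')\|\geq\|y-y'\|$.

Let $\Phi$ be the countable set of all functions on $\ell_\infty$ of the form
$$\phi(x)=\min_{i\leq k}\big(c_i+\|(x|n)-z_i\|\big),\qquad k,n\geq1,\ c_i\in\Q,\ z_i\in\Q^n.$$
They are $1$-Lipschitz, so $s(y)(\phi)=\phi(j(y))-\phi(j(0))$ defines a Lipschitz map $s:Y\to\ell_\infty(\Phi)$.

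Take $y_0=0$, $y_1,\dots,y_k\in Y$, a norm-one functional $y^*$ and $\varepsilon>0$. Choose $n$ such that $\|(j(y_i)-j(y_l))|n\|\geq\|y_i-y_l\|-\varepsilon$ for all $i,l$. Choose $c_i$ within $\varepsilon$ of $y^*(y_i)$ and $z_i$ within $\varepsilon$ of $j(y_i)|n$. In the minimum defining $\phi(j(y_l))$, the term $i=l$ is at most $y^*(y_l)+2\varepsilon$. Every term is at least $y^*(y_i)+\|y_i-y_l\|-3\varepsilon\geq y^*(y_l)-3\varepsilon$. So $|s(y_l)(\phi)-y^*(y_l)|\leq6\varepsilon$ for all $l$. As $y^*$ and $\varepsilon$ were arbitrary, for all scalars $t_l$ we get
$$\Big\|\sum_l t_ly_l\Big\|\leq\Big\|\sum_l t_ls(y_l)\Big\|.$$

Thus $s(y)\mapsto y$ extends to an operator from the closed span of $s[Y]$ to $Y$. By injectivity it extends further to $\ell_\infty(\Phi)$. By Lemma \ref{AL}, $Y$ is a Lipschitz factor of $\ell_\infty$. By (F2), $Y$ contains a copy of $\ell_\infty$, which is necessarily complemented. Lemma \ref{decomposition}(2) completes the proof.
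\end{proof}

\section{Comparing measure algebras with free algebras}

For $\lambda\leq\cc$ the next proposition amounts to the $\sigma$-linkedness of $\M_\lambda$, proved in \cite{DS}. We write $\mu(a\mid b)=\mu(a\wedge b)/\mu(b)$.

\begin{proposition}\label{measure-free}
$\M_\lambda\approx\F_\lambda$ for every infinite $\lambda$. In particular, $\M_\lambda$ is $\sigma$-linked for $\lambda\leq\cc$.
\end{proposition}

\begin{proof}
Only $\M_\lambda\preceq\F_\lambda$ needs an argument. Let $\mu=\mu_\lambda$ and $a\in\M_\lambda^+$. Since $a$ can be approximated in measure by clopen sets, there is a cylinder $[\sigma]$ with $\mu(a\mid[\sigma])>3/4$. Let $k=|\dom\sigma|$. Next choose a clopen set $U$ with $\mu(a\triangle U)<4^{-k}/8$, depending on a finite set of coordinates $F\supseteq\dom\sigma$. Extend $\sigma$ to $\bar\sigma:F\to\{0,1,2\}$ by giving it the value $2$ on $F\setminus\dom\sigma$.

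Let $a'$ be another element, with data $\sigma',k',U',F',\bar\sigma'$. Suppose that $k=k'$ and that $\bar\sigma,\bar\sigma'$ agree on $F\cap F'$. We show that $a\wedge a'\neq0$.

The union $\rho=\sigma\cup\sigma'$ is a function, and $\mu([\rho])\geq4^{-k}$. Moreover $F\cap\dom\sigma'\subseteq\dom\sigma$, so the coordinates in $\dom\rho\setminus\dom\sigma$ lie outside $F$. Hence $\mu(U\mid[\rho])=\mu(U\mid[\sigma])$, and
$$\mu(a\mid[\rho])\geq\mu(U\mid[\rho])-\tfrac18=\mu(U\mid[\sigma])-\tfrac18\geq\mu(a\mid[\sigma])-\tfrac14>\tfrac12.$$
By symmetry $\mu(a'\mid[\rho])>1/2$, so $a$ and $a'$ are not disjoint.

The space $\{0,1\}^\lambda$ is homeomorphic to $\{0,1\}^\N\times\{0,1,2\}^\lambda$. Fix pairwise disjoint nonempty clopen sets $V_k\subseteq\{0,1\}^\N$ for $k\in\N$. By the above, $h(a)=V_k\times[\bar\sigma]$ witnesses $\M_\lambda\preceq\F_\lambda$. Finally, for $\lambda\leq\cc$ we have $\F_\lambda\preceq\wp(\N)$ by (F4).
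\end{proof}

\begin{proposition}\label{positive}
If $\B$ is infinite and complete, $|\B|=\lambda$, and $K_\B$ carries a strictly positive Radon probability measure $\mu$, then $\B\approx\M_\lambda$.
\end{proposition}

\begin{proof}
By strict positivity, $\B$ embeds into the measure algebra of $\mu$. Since $C(K_\B)$ is dense in $L_1(\mu)$, that algebra embeds into $\M_\lambda$ by (F3). Proposition \ref{measure-free} and (F4) now give $\B\preceq\M_\lambda\preceq\F_\lambda\preceq\B$.
\end{proof}

\begin{lemma}\label{exponent}
Let $(\lambda_i)_{i\in I}$ be a nonempty family of infinite cardinals and $\Lambda=\prod_{i\in I}\lambda_i$. Then $\M_\Lambda\preceq\prod_F\M_{\lambda_F}$, where $F$ runs over the nonempty finite subsets of $I$ and $\lambda_F=\max_{i\in F}\lambda_i$.
\end{lemma}

\begin{proof}
By Proposition \ref{measure-free} it suffices to prove $\F_\Lambda\preceq\prod_F\F_{\lambda_F}$. Regard $\Lambda$ as the Cartesian product of the $\lambda_i$, and $\lambda_F$ as the Cartesian product over $F$. Given a cylinder $[\sigma]$, choose $F$ such that $x\mapsto x|F$ is one-to-one on $\dom\sigma$. Send $[\sigma]$ to the cylinder in the $F$-th factor determined by $x|F\mapsto\sigma(x)$. Disjoint cylinders disagree at some $x$. So their images either lie in different factors or disagree at $x|F$.
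\end{proof}

\section{Obstructions to linear isomorphisms}

The first obstruction is due to Rosenthal \cite{Ros2}. We include its short proof.

\begin{proposition}\label{no-injection}
If $\lambda$ is uncountable, then no operator from $L_\infty(\mu_\lambda)$ to $\ell_\infty$ is one-to-one.
\end{proposition}

\begin{proof}
Let $\phi_n$ be the coordinates of such an operator. Obtain $g_n$ and $A_n$ from (F6), with $\mu_\lambda(A_n)<2^{-n-2}$. The complement $A$ of $\bigcup_nA_n$ has positive measure. Up to null sets, $1_A$ and all the $g_n$ depend on a countable set of coordinates. For $\alpha$ outside this set, $r_\alpha1_A$ is nonzero and is annihilated by every $\phi_n$.
\end{proof}

\begin{proposition}\label{F-space}
If a subspace $Y$ of $\ell_\infty$ is isomorphic to a complemented subspace of $C(K)$ for a compact $F$-space $K$, then $Y$ is injective.
\end{proposition}

\begin{proof}
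We may assume that $Y\neq\{0\}$. Let $P:C(K)\to Y$ be an operator with a bounded linear right inverse. Its coordinates are Radon measures $\nu_n$. Let $L$ be the support of $\sum_n2^{-n}|\nu_n|$. Then $Pf$ depends only on $f|L$, so by Tietze's theorem $P$ factors through $C(L)$. Hence the identity of $Y$ factors through $C(L)$, which is injective by (F5) and (F1).
\end{proof}

We now build $2^\cc$ different $\sigma$-linked algebras. The building blocks are of the kind used by Argyros \cite{Arg} to obtain c.c.c. compact spaces without strictly positive measures. An almost disjoint family will make them independent of each other.

Let $k_0=2$ and $k_{n+1}=(n+2)k_n(2^nk_1\cdots k_n)^n$. Consider the compact metric space
$$D=\{x\in\N^\N: x(n)<k_{n+1}\text{ for all }n\}.$$
Fix an almost disjoint family $\mathcal N$ of $\cc$ infinite subsets of $\N$. For nonempty $S\subseteq\mathcal N$ let $L_S$ consist of all $Z\subseteq S\times D$ such that
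\begin{equation}\label{thin}
|\{x(j):(N,x)\in Z,\ x|j=t\}|\leq k_j\qquad\text{for all }N\in S,\ j\in N,\ t\in\N^j.
\end{equation}
This is a closed subset of $\{0,1\}^{S\times D}$ which is closed under subsets and contains all singletons. It is homeomorphic to $\prod_{N\in S}L_{\{N\}}$. Let $\B_S$ be its algebra of regular open sets, which is infinite and complete. The clopen sets
$$U(p,q)=\{Z\in L_S:p\subseteq Z,\ q\cap Z=\emptyset\},$$
where $p\in L_S$ and $q\subseteq S\times D$ are finite and disjoint, form a dense subset of $\B_S^+$.

We say that $N$ {\sl occurs} in $p$ if $(N,x)\in p$ for some $x$. Put $(N,x)|l=(N\cap l,x|l)$ and $p|l=\{z|l:z\in p\}$. An integer $l$ {\sl separates} $(p,q)$ if $z\mapsto z|l$ is one-to-one on $p\cup q$, and $N\mapsto N\cap l$ is one-to-one on the sets occurring in $p$. Every sufficiently large $l$ separates $(p,q)$.

\begin{lemma}\label{amalgam}
Suppose that $l\leq n$, that $l$ separates $(p_i,q_i)$ for each $i<r$, and that $p_i|n$ does not depend on $i$. Suppose also that $r\leq k_j$ whenever $j\geq n$ belongs to a set occurring in some $p_i$. Then $\bigcap_{i<r}U(p_i,q_i)\neq\emptyset$.
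\end{lemma}

\begin{proof}
We show that $p=\bigcup_{i<r}p_i$ lies in the intersection. Since $p|l=p_i|l$ is disjoint from $q_i|l$, we have $p\cap q_i=\emptyset$ for every $i$. It remains to check \eqref{thin} for $Z=p$. Fix $N$ occurring in some $p_{i_0}$, and fix $j\in N$ and $t\in\N^j$.

If $j\geq n$, then each $p_i$ contains at most one pair $(N,x)$ with $x|j=t$. So the set in \eqref{thin} has at most $r\leq k_j$ elements.

Let $j<n$. For each $(N,x)\in p$ there is $(N',x')\in p_{i_0}$ with the same restriction to $n$. Both $N$ and $N'$ occur in $p_{i_0}$ and $N\cap l=N'\cap l$, so $N=N'$. Hence the set in \eqref{thin} is the same for $p$ as for $p_{i_0}\in L_S$.
\end{proof}

\begin{proposition}\label{many}
Each $\B_S$ is $\sigma$-linked. For $M\in\mathcal N$, the space $C(L_{\{M\}})$ embeds isomorphically into $C(K_{\B_S})$ if and only if $M\in S$. So the spaces $C(K_{\B_S})$ are pairwise nonisomorphic.
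\end{proposition}

\begin{proof}
Choose a separating $l$ for each $(p,q)$. There are countably many pairs $(l,p|l)$. Two basic sets with the same pair intersect, by Lemma \ref{amalgam} with $r=2$ and $n=l$. So $\B_S$ is $\sigma$-linked.

If $M\in S$, then the clopen algebra of $L_{\{M\}}$ embeds into $\B_S$, which gives an isometric embedding.

Now let $M\notin S$, and suppose that an operator $T:C(L_{\{M\}})\to C(K_{\B_S})$ satisfies $\|Tf\|\geq2\|f\|$ for all $f$. For $x\in D$ let $e_x$ be the characteristic function of $\{Z:(M,x)\in Z\}$. It has norm one. So there are a sign $\epsilon_x$ and a basic set $U(p_x,q_x)$ on which $\epsilon_xTe_x\geq1$. By almost disjointness we can choose $l_x$ which separates $(p_x,q_x)$ and satisfies $N\cap M\subseteq l_x$ for all $N$ occurring in $p_x$.

By the Baire category theorem there are $l,d$ such that
$$E=\{x\in D:l_x=l,\ |p_x|=d\}$$
is dense in some cylinder of $D$. Take $n\in M$ larger than $l$, $d$, $\|T\|$ and the length of this cylinder. Then there are points $x_c\in E$, for $c<k_{n+1}$, with a common restriction to $n$ and with $x_c(n)=c$.

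The set $p_{x_c}|n$ takes at most $(2^nk_1\cdots k_n)^n$ values. So it is constant on a set $H\subseteq k_{n+1}$ with $|H|\geq(n+2)k_n$. Since $n\in M$ and $n\geq l$, the number $n$ belongs to no set occurring in any $p_{x_c}$. For $j>n$ we have $|H|\leq k_j$. Thus, by Lemma \ref{amalgam}, the sets $U(p_{x_c},q_{x_c})$ for $c\in H$ have a nonzero meet in $\B_S$.

On the other hand, by \eqref{thin} at most $k_n$ of the functions $e_{x_c}$ are nonzero at any point of $L_{\{M\}}$. Therefore
$$(n+2)k_n\leq|H|\leq\Big\|T\Big(\sum_{c\in H}\epsilon_{x_c}e_{x_c}\Big)\Big\|\leq\|T\|k_n,$$
which contradicts the choice of $n$.
\end{proof}

\section{Uniform embeddings between the spaces $L_\infty(\mu)$}

In this section $\theta$ is always $0$ or an infinite cardinal. It is immediate from the definition that $d_\theta(\A\times\B)=d_\theta(\A)\cdot d_\theta(\B)$.

\begin{lemma}\label{normal}
Let $\B$ be an infinite measure algebra of a localizable measure. There are finitely many pairs $(\kappa_j,\Lambda_j)$ of infinite cardinals, with $\Lambda_j^{\kappa_j}=\Lambda_j$, such that
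$$\B\approx\B'=\prod_j(\M_{\Lambda_j})^{\kappa_j}\qquad\text{and}\qquad d_\theta(\B)=\max\big(\{1\}\cup\{\Lambda_j:\kappa_j>\theta\}\big)\ \text{ for all }\theta.$$
\end{lemma}

\begin{proof}
Write $\B=\wp(\Gamma)\times\prod_{i\in I}\M_{\lambda_i}$ as in (F3). If $\Gamma$ is infinite, replace $\wp(\Gamma)\cong\wp(\N)^\Gamma$ by $(\M_\omega)^\Gamma$. These algebras are $\approx$-equivalent by \eqref{products}. For both of them $d_\theta$ is $2^{|\Gamma|}$ if $\theta<|\Gamma|$, and is $1$ otherwise. If $\Gamma$ is finite, then $I\neq\emptyset$, and omitting $\wp(\Gamma)$ changes neither the $\approx$-class nor the cardinals $d_\theta$. So we may assume that $\Gamma=\emptyset$. As $\M_\lambda$ is isomorphic to its countable power, we may also assume that each $\lambda_i$ is repeated infinitely often.

The cardinal $\kappa(i)=|\{i'\in I:\lambda_{i'}\geq\lambda_i\}|$ is a nonincreasing function of $\lambda_i$. So it takes finitely many values $\kappa_1<\dots<\kappa_r$, all infinite. Let $I_j=\{i:\kappa(i)=\kappa_j\}$. Taking $i\in I_j$ with the least $\lambda_i$, we see that $|I_1\cup\dots\cup I_j|=\kappa_j$. Hence $|I_j|=\kappa_j$, and for each $i\in I_j$ there are $\kappa_j$ indices $i'\in I_j$ with $\lambda_{i'}\geq\lambda_i$.

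Fix $j$, and put $\kappa=\kappa_j$, $\Lambda=\Lambda_j=\prod_{i\in I_j}\lambda_i$ and $\B_j=\prod_{i\in I_j}\M_{\lambda_i}$. A recursion of length $\kappa$ gives the following.
\begin{enumerate}
\item[$(*)$] Let $E\subseteq I_j$ with $|E|<\kappa$, and let $(\nu_\xi)_{\xi<\kappa}$ take values in $\{\lambda_i:i\in I_j\}$. Then there is a one-to-one $e:\kappa\to I_j\setminus E$ with $\nu_\xi\leq\lambda_{e(\xi)}$ for all $\xi$.
\end{enumerate}
Listing each $\lambda_i$ $\kappa$ times, we obtain $\Lambda^\kappa\leq\prod_{i\in I_j\setminus E}\lambda_i\leq\Lambda$. In particular $|\B_j|=\Lambda=\Lambda^\kappa$.

A $\theta$-small element of $\B_j$ has at most $\theta$ nonzero coordinates, so $d_\theta(\B_j)=\Lambda$ for $\theta<\kappa$. For $\theta\geq\kappa$ the unit is $\theta$-small, so $d_\theta(\B_j)=1$. Finally, by Lemma \ref{exponent}, \eqref{products} and $(*)$,
$$\B_j\preceq(\M_\Lambda)^\kappa\preceq\Big(\prod_F\M_{\lambda_F}\Big)^\kappa\preceq\B_j,$$
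where $F$ runs over the $\kappa$ nonempty finite subsets of $I_j$. It remains to take the product over $j$.
\end{proof}

\begin{lemma}\label{no-uniform}
Let $\tau$ and $\A$ be as in Lemma \ref{concentration}. Let $Z$ be a Banach space and $\Lambda$ an infinite cardinal with $|Z|^\tau<\Lambda$. Then $\ell_\infty(\tau,L_\infty(\mu_\Lambda))$ does not embed uniformly into $C(K_\A)\oplus Z$.
\end{lemma}

\begin{proof}
Suppose that $u=(u_1,u_2)$ is a uniform embedding. Choose $\delta>0$ and then $k\geq1$ such that
$$\|x-x'\|\geq1\ \Rightarrow\ \|u(x)-u(x')\|>2\delta,\qquad \|x-x'\|\leq\tfrac1k\ \Rightarrow\ \|u(x)-u(x')\|\leq\delta.$$
For $g:\tau\to\Lambda$ and $v\in[\tau]^k$ define $x_{g,v}\in\ell_\infty(\tau,L_\infty(\mu_\Lambda))$ by
$$x_{g,v}(\xi)=\tfrac1k\,|\{\alpha\in v:\alpha>\xi\}|\;r_{g(\xi)}.$$
If $v,w$ interlace, then $\|x_{g,v}-x_{g,w}\|\leq1/k$. So Lemma \ref{concentration} gives a club $C_g$ such that
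\begin{equation}\label{close}
\|u_1(x_{g,v})-u_1(x_{g,w})\|\leq\delta\qquad\text{for all }v,w\in[C_g]^k.
\end{equation}
If $\max v<\min w$, then $\|x_{g,v}-x_{g,w}\|=1$. For $Z=\{0\}$ this already contradicts \eqref{close}.

So assume that $Z\neq\{0\}$. Let the {\sl colour} of $g$ be the pair formed by $C_g$ and the function $v\mapsto u_2(x_{g,v})$. There are at most $2^\tau\cdot|Z|^\tau=|Z|^\tau<\Lambda$ colours. Let $v_g$ consist of the first $k$ elements of $C_g$, and let $\gamma_g=\max v_g$.

We claim that there are distinct $g,g'$ of the same colour with $g|\gamma_g=g'|\gamma_g$. Suppose not, and define $g^*:\tau\to\Lambda$ by recursion. Given $g^*|\xi$, each colour has at most one function $g$ with $\gamma_g\leq\xi$ and $g|\xi=g^*|\xi$. So we can choose $g^*(\xi)$ different from $g(\xi)$ for all these $g$. But at $\xi=\gamma_{g^*}$ the function $g^*$ is itself one of them, which is absurd.

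Take $g,g'$ as in the claim and let $v=v_g=v_{g'}$. Then $x_{g,v}=x_{g',v}$. Choose $\xi$ with $g(\xi)\neq g'(\xi)$, and $w\in[C_g]^k$ with $\min w>\xi$. Then $\|x_{g,w}-x_{g',w}\|=2$. However, $u_2$ takes the same value at these two points. By \eqref{close}, applied to $g$ and to $g'$, the values of $u_1$ at them differ by at most $2\delta$. This contradicts the choice of $\delta$.
\end{proof}

\begin{proposition}\label{order}
For infinite measure algebras $\A,\B$ of localizable measures the following are equivalent:
\begin{enumerate}
\item $\A\preceq\B$;
\item $C(K_\A)$ embeds uniformly into $C(K_\B)$;
\item $d_\theta(\A)\leq d_\theta(\B)$ for all $\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{normal} gives pairs $(\kappa_j,\Lambda_j)$ and an algebra $\A'$ for $\A$, and pairs $(\kappa'_l,\Lambda'_l)$ and an algebra $\B'$ for $\B$. Proposition \ref{lifting} shows that (1) implies (2).

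Assume (2). For $\theta=0$, condition (3) follows by comparing densities. Let $\theta$ be infinite, let $\tau=\theta^+$, and suppose that $d_\theta(\A)>d_\theta(\B)$. Then $d_\theta(\A)=\Lambda_j$ for some $j$ with $\kappa_j\geq\tau$, so $C(K_{\A'})$ contains $\ell_\infty(\tau,L_\infty(\mu_{\Lambda_j}))$.

Write $C(K_{\B'})=Y\oplus Z$, where $Y$ comes from the factors with $\kappa'_l\leq\theta$ and $Z$ from the others. The algebra underlying $Y$ has no disjoint family of size $\tau$ (if $Y=\{0\}$, enlarge it to $\mathbb R$). Also $|Z|^\tau=d_\theta(\B)<\Lambda_j$, because $(\Lambda'_l)^{\kappa'_l}=\Lambda'_l$. By Lemma \ref{no-uniform}, $C(K_{\A'})$ does not embed uniformly into $C(K_{\B'})$. In view of Proposition \ref{equivalent}, this contradicts (2).

Assume (3) and fix $j$. Let $\theta$ be the largest among $0$ and those $\kappa'_l$ which are smaller than $\kappa_j$. Then $\Lambda_j\leq d_\theta(\A)\leq d_\theta(\B)$. So $\Lambda_j\leq\Lambda'_l$ for some $l$ with $\kappa'_l>\theta$, and the choice of $\theta$ gives $\kappa'_l\geq\kappa_j$. Hence $(\M_{\Lambda_j})^{\kappa_j}\preceq\B'$. Since $\B'$ is isomorphic to its finite powers, \eqref{products} gives $\A'\preceq\B'$, which proves (1).
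\end{proof}

\section{Questions}

We have not characterized all Banach spaces which are Lipschitz isomorphic to $\ell_\infty$, nor classified all injective spaces. In particular, we do not know the answers to the following.

\begin{questions}\
\begin{enumerate}
\item Is $\ell_\infty$ Lipschitz isomorphic to $\ell_\infty\oplus c_0$?
\item If $\B$ is complete and $C(K_\B)\sim\ell_\infty$, must $\B$ be $\sigma$-linked?
\item Is every injective Banach space Lipschitz isomorphic to a $1$-injective space?
\end{enumerate}
\end{questions}

In (2) the algebra must at least be c.c.c. To see this, let $(a_\alpha)_{\alpha<\tau}$ be a strictly increasing chain in a Boolean algebra, with $\tau$ regular and uncountable. For $v\in[\tau]^k$ put $x_v=\frac1k\sum_{\alpha\in v}1_{a_\alpha}$. Then $\|x_v-x_w\|\leq1/k$ if $v,w$ interlace, and $\|x_v-x_w\|=1$ if $\max v<\min w$. By Lemma \ref{concentration}, a space containing these vectors for all $k$ embeds uniformly into $C(K_\A)$, with $\A$ complete, only if $\A$ has a disjoint family of size $\tau$. A complete algebra which is not c.c.c. has such a chain of length $\omega_1$.

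Amir's theorem that $\ell_\infty/c_0$ is not injective (see \cite{KR}), taken together with Theorem \ref{main-ideal}, suggests one more problem.

\begin{question}
Is it consistent that $\ell_\infty/c_0$ is Lipschitz isomorphic to a $1$-injective space?
\end{question}

The algebra $\wp(\N)/Fin$ has a strictly increasing chain whose length is the bounding number $\mathfrak b$. By the preceding argument, such a $1$-injective space would have density at least $2^{\mathfrak b}$. So a positive answer requires $2^{\mathfrak b}=\cc$, which fails under the continuum hypothesis and under Martin's axiom.

\end{document}
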